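# Almost all polynomials have Poisson statistics along the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $d\ge 3$ and almost all $\mathbf x\in[0,1)^d$, the fractional parts of $x_1p+\ldots+x_dp^d$, with $p$ running through the primes, have Poisson local statistics. In particular, their normalised gaps are exponentially distributed. The convergence holds along the full sequence of lengths. The primes may be replaced by the sums of two squares, or by the integers $n$ with no prime factor below $\exp((\log n)^{\vartheta})$, for any $0<\vartheta<1$. The statement for primes is false when $d=1$.

## 1. Introduction

### 1.1. Background and motivation

Let $\mathsf T=\mathbb R/\mathbb Z$ and $\mathsf T_d=\mathsf T^d$. Chen, Kerr, Maynard and Shparlinski [4] proved that, for $d\ge2$ and almost all $\mathbf x\in\mathsf T_d$, the Weyl sums with phase $x_1n+\ldots+x_dn^d$ are of order $N^{1/2}$ for infinitely many lengths $N$. They deduced that the discrepancy of a typical polynomial sequence is infinitely often $\gg N^{1/2}$, as it is for independent random points.

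A central problem of the metric theory is whether this resemblance to random points persists down to the scale of the mean gap. The number of points in a moving interval of that length is governed by the Weyl sums at all multiples $j\mathbf x$, with $|j|$ up to the number of points. One expects this number to have a Poisson limit law for almost every $\mathbf x$.

Here we establish this law, in every degree $d\ge3$, when the variable runs through the primes or through another sifted set.

### 1.2. Previous results and questions

Rudnick and Sarnak [16] proved that $xn^d$, $d\ge 2$, has Poissonian pair correlation for almost all $x$. For quadratic phases with a linear term, see Zelditch [22]. Rudnick, Sarnak and Zaharescu [17] conjectured that $xn^2$ has exponential gaps for typical $x$. They obtained Poisson statistics along special subsequences of lengths for a null set of very well approximable $x$; see [6] for higher powers.

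More recently, Lutsko, Rome and Technau [12] obtained Poissonian correlations of $xn^d$, for almost all $x$, up to an order that grows with $d$. This shows that the gap distribution is approximately exponential when $d$ is large. Technau and Yesha [20] have results of the same type for $n^\alpha$.

The full Poisson law is known for lacunary dilates [18], for geometric progressions [1] and for certain sequences of logarithmic growth [13]. These proofs compute the correlations of all orders. That approach meets an obstruction for polynomials, since rare clusters can make the high correlations diverge [17].

Along the primes, Walker [21] showed that $xp$ fails to have Poissonian pair correlation for almost all $x$. We know of no earlier almost everywhere limit law for the gaps of a polynomial of fixed degree, either along the integers or along the primes.

### 1.3. Outline of the method

We do not count solutions of Diophantine equations. Adding $b(n)/q$ to the phase, where $q$ is a prime slightly larger than $\log N$, turns the problem into one about a set of points in $\mathbb F_q^2$ and the graphs of cubic polynomials $b$.

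Suppose that many parallel families of these curves meet the set in a non-Poisson way. We show that many of its points can then be predicted from a short description. On the other hand, the distribution of a random polynomial is invariant under translation of the variable. The large sieve shows that a random translate of the primes is too unpredictable to admit such a description.

Several ideas are borrowed. The comparison of consecutive factorial moments is that of the Stein–Chen method [5]. The link between unpredictability and Poisson behaviour goes back to work on Davidson's problem for line processes; see Papangelou [15] and Kallenberg [9]. Short descriptions followed by a union bound are the basis of the container method [2, 11, 19]. Decoding from a sparse random sample appears in Katz and Trevisan [10]. Sieve bounds for tuples are applied to random translates of the primes by Gallagher [7].

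### 1.4. Notation and conventions

We write $\lambda$ for Lebesgue measure, $\mathbf P$ and $\mathbf E$ for probability and expectation, and
$$(n)_j=n(n-1)\cdots(n-j+1),\qquad (n)_0=1.$$
The letter $p$ denotes a prime, and $L=\log N$. Implied constants and $o(1)$ terms may depend on parameters that have been declared fixed, but not on the coefficients of the polynomial.

## 2. Main results

### 2.1. Results on local statistics

For an infinite set $\mathcal S\subseteq\mathbb N$, put $\mathcal S_N=\mathcal S\cap[1,N]$ and $M=\#\mathcal S_N$.

**Definition 2.1.** We call $\mathcal S$ *sifted* if there are $\kappa,\vartheta\in(0,1]$, a set of primes $\mathcal Q$ and numbers $Z_N$ with $\log Z_N\ge L^{\vartheta+o(1)}$ such that:

1. $\sum_{p\in\mathcal Q,\ p\le z}1/p\ge(\kappa+o(1))\log\log z$ as $z\to\infty$;
2. all but $o(M)$ elements of $\mathcal S_N$ have no prime factor in $\mathcal Q\cap(L^{10},Z_N]$;
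3. $M\ge NL^{-\kappa\vartheta+o(1)}$.

The following sets are sifted.

- The primes, and any set of primes of positive lower relative density, with $\kappa=\vartheta=1$ and $Z_N=N^{1/2}$.
- The sums of two squares, with $\kappa=1/2$, $\vartheta=1$, $Z_N=N$ and $\mathcal Q=\{p\equiv3 \bmod 4\}$. An exception to (2) is divisible by $p^2$ for some $p>L^{10}$.
- For $0<\vartheta<1$, the integers $n$ with no prime factor below $\exp((\log n)^\vartheta)$, with $\kappa=1$ and $Z_N=\exp((L/2)^\vartheta)$. This set has density of order $(\log N)^{-\vartheta}$, and $\vartheta$ may be arbitrarily small.

Fix $\xi\in\mathbb R$, and for $\mathbf x\in\mathsf T_d$ let
$$f_{\mathbf x}(X)=x_1X+\ldots+x_dX^d+\xi X^{d+1}.$$
The main case is $\xi=0$. For a finite union $U\subseteq\mathbb R$ of bounded intervals and an integer $i\ge0$, define
$$E_N(\mathbf x;U,i)=\lambda\Big(\Big\{u\in\mathsf T:\ \#\{n\in\mathcal S_N:\ f_{\mathbf x}(n)+u\in M^{-1}U+\mathbb Z\}=i\Big\}\Big).$$

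**Theorem 2.2.** *Let $d\ge3$, let $\xi\in\mathbb R$ and let $\mathcal S$ be sifted. For almost all $\mathbf x\in\mathsf T_d$ we have, for all $U$ and $i$,*
$$\lim_{N\to\infty}E_N(\mathbf x;U,i)=e^{-\lambda(U)}\frac{\lambda(U)^i}{i!}.$$

By the standard criterion in terms of void probabilities and intensity, this says that the rescaled points, viewed from a uniformly random origin, converge in distribution to the Poisson process of intensity one. Since $\xi$ is arbitrary, in degrees at least four the leading coefficient may be prescribed.

Theorem 2.2 follows from a bound on the exceptional set that is summable along geometric sequences.

**Theorem 2.3.** *Let $d,\xi,\mathcal S$ be as above. For any $U$, $i$ and $\eta>0$ there is $c>0$ such that*
$$\lambda\left(\left\{\mathbf x\in\mathsf T_d:\ \left|E_N(\mathbf x;U,i)-e^{-\lambda(U)}\frac{\lambda(U)^i}{i!}\right|>\eta\right\}\right)\ll(\log N)^{-1-c}.$$

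### 2.2. Applications to gaps

The points $f_{\mathbf x}(n)$, $n\in\mathcal S_N$, counted with multiplicity, cut $\mathsf T$ into $M$ arcs. Denote their lengths by $\delta_1,\ldots,\delta_M$.

**Corollary 2.4.** *Let $d,\xi,\mathcal S$ be as above. For almost all $\mathbf x\in\mathsf T_d$ and all $s>0$,*
$$\lim_{N\to\infty}\frac1M\#\{r\le M:\ M\delta_r>s\}=e^{-s}.$$

Some restriction on the degree is necessary. The obstruction in degree one comes from good rational approximations, as in [21].

**Proposition 2.5.** *Let $d=1$, $\xi=0$ and let $\mathcal S$ be the set of primes. For almost all $x\in\mathsf T$,*
$$\limsup_{N\to\infty}E_N(x;[0,1],0)=1.$$

Our results do not cover $d=2$, the set $\mathcal S=\mathbb N$, or monomials. In particular, they do not settle the conjecture of [17]; see Section 6.

## 3. Preliminaries

### 3.1. Some standard tools

We use two forms of the large sieve; see [8, Chapter 7].

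**Lemma 3.1.** *Let $\mathcal H\subseteq\{1,\ldots,N\}$ and $Q\ge1$. Then*
$$\sum_{p\le Q}p\sum_{a=1}^p\Big(\#\{n\in\mathcal H:\ n\equiv a \bmod p\}-\frac{\#\mathcal H}p\Big)^2\le(N+Q^2)\,\#\mathcal H.\tag{3.1}$$
*If $\mathcal H$ avoids $\omega(p)<p$ residue classes modulo each prime $p$, then*
$$\#\mathcal H\le(N+Q^2)\Bigg(\sum_{\substack{m\le Q\\ m\text{ square-free}}}\ \prod_{p\mid m}\frac{\omega(p)}{p-\omega(p)}\Bigg)^{-1}.\tag{3.2}$$

We also use McDiarmid's inequality [14].

**Lemma 3.2.** *Let $F$ be a real function of finitely many independent random variables. Suppose that changing the $r$-th variable changes $F$ by at most $c_r$. Then for $a>0$,*
$$\mathbf P(|F-\mathbf EF|\ge a)\le2\exp\Big(-2a^2\Big/\sum_r c_r^2\Big).$$

### 3.2. Translates of sifted sets

From now on $\mathcal S$ is a fixed sifted set and $N$ is large. Note that $N/M\le L^{1+o(1)}$.

**Lemma 3.3.** *Fix $\gamma>0$. There are a prime $q\in[L^{1+\gamma},2L^{1+\gamma}]$ and a set $\mathcal A\subseteq\mathcal S_N$ with $\#\mathcal A=(1+o(1))M$ such that:*

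- *no element of $\mathcal A$ has a prime factor in $\mathcal Q\cap(L^{10},Z_N]$;*
- *each residue class modulo $q$ contains at most $2M/q$ elements of $\mathcal A$.*

*Proof.* The interval contains $\gg L^{1+\gamma}/\log L$ primes. By (3.1), for one of them the numbers $M_a=\#\{n\in\mathcal S_N:n\equiv a\bmod q\}$ satisfy
$$\sum_{a=1}^q(M_a-M/q)^2\ll\frac{NM\log L}{q^2}=o(M^2/q).$$
If $M_a>2M/q$, then $M_a\le2(q/M)(M_a-M/q)^2$. Hence such classes contain $o(M)$ elements in total. We delete these elements and the exceptions in Definition 2.1(2). $\square$

The next lemma says that a random translate of $\mathcal A$ is very unlikely to have many points in a prescribed small set.

**Lemma 3.4.** *Let $\mathcal A$ be as in Lemma 3.3 and let $h$ be uniform in $\{1,\ldots,N\}$. Fix $0<\sigma<1$ and put $k=\lfloor L^{1-\sigma}\rfloor$. Uniformly over sets of integers $\mathcal T\subseteq(-N,N)$ and real $m\ge2k$,*
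$$\mathbf P\big(\#(\mathcal T\cap(\mathcal A-h))\ge m\big)\le\left(\frac{\#\mathcal T}{m}\,L^{-\kappa\min\{\sigma,\vartheta\}+o(1)}\right)^k.$$

*Proof.* Define $z_0$ by $\log z_0=\min\{\log Z_N,L^\sigma/8\}$, and let $\mathcal Q_0=\mathcal Q\cap(L^{10},z_0]$. The primes up to $L^{10}$ have reciprocal sum $O(\log\log L)$, so
$$\Sigma:=\sum_{p\in\mathcal Q_0}\frac1p\ge\big(\kappa\min\{\sigma,\vartheta\}+o(1)\big)\log L.$$

Take distinct $n_1,\ldots,n_k\in\mathcal T$, and let $\mathcal H$ be the set of $h$ for which all $n_r+h$ lie in $\mathcal A$. For $p\in\mathcal Q_0$, this set avoids the classes $-n_r\bmod p$. Let $\omega(p)\le k<p$ be the number of these classes, and put $\omega(p)=0$ for all other primes.

Form a random square-free integer by including each prime $p$ independently with probability $\omega(p)/p$. The expectation of its logarithm is at most
$$k\sum_{p\le z_0}\frac{\log p}p\le k(\log z_0+O(1))\le L/4.$$
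It is therefore at most $N^{1/2}$ with probability at least $1/2$. Equivalently, the sum in (3.2) with $Q=N^{1/2}$ is at least $\frac12\prod_p(1-\omega(p)/p)^{-1}$. Thus
$$\#\mathcal H\le4N\exp\Big(-\sum_p\omega(p)/p\Big).$$

For $p\in\mathcal Q_0$ we have $\omega(p)=k$, unless $p$ divides one of the differences $n_r-n_{r'}$. There are at most $k^2L$ such primes, and each exceeds $L^{10}$. Hence $\sum_p\omega(p)/p\ge k\Sigma-1$, and $\#\mathcal H\le4eNe^{-k\Sigma}$.

For $X=\#(\mathcal T\cap(\mathcal A-h))$, it follows that
$$\mathbf E(X)_k\le4e\,(\#\mathcal T)^ke^{-k\Sigma}.$$
Since $(X)_k\ge(m/2)^k$ whenever $X\ge m$, Markov's inequality completes the proof. $\square$

## 4. Some properties of cubic curves over finite fields

### 4.1. Incidences along a set of directions

Let $q$ be a large prime. A *column* of $\mathbb F_q^2$ is a set $\{t\}\times\mathbb F_q$. A *curve* is a polynomial $b\in\mathbb F_q[X]$ of degree at most three, identified with its graph. A *direction* is a curve $g$ with $g(0)=0$.

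There are $q^3$ directions. For each direction $g$, the curves $g+c$, $c\in\mathbb F_q$, partition $\mathbb F_q^2$. We denote the one that contains $z$ by $b_{g,z}$.

In this subsection $\mathcal D$ is any set of at least $q^2$ directions, $\mathbf E_g$ is the average over $g\in\mathcal D$, and
$$w(z,z')=\frac{\#\{g\in\mathcal D:\ z'\in b_{g,z}\}}{\#\mathcal D}.$$
Thus $w(z,z)=1$, and $w(z,z')=0$ for distinct points of the same column.

**Lemma 4.1.** *If $T\subseteq\mathbb F_q^2$ has at most $H$ points in each column, then*
$$\sum_{z\in\mathbb F_q^2}\ \sideset{}{^*}\sum_{z'\in T}\big(w(z,z')-1/q\big)^2\le2H,$$
*where the star restricts $z'$ to columns other than that of $z$.*

*Proof.* Identify directions with their coefficient vectors in $\mathbb F_q^3$. Put $\Gamma(t)=(t,t^2,t^3)$ and $\phi(\zeta)=\mathbf E_g\exp(2\pi i\,g\cdot\zeta/q)$. By Parseval's identity,
$$\sum_{\zeta\in\mathbb F_q^3}|\phi(\zeta)|^2=q^3/\#\mathcal D\le q.$$

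Let $z'=(t',v')$ and $t\ne t'$. The function $v\mapsto w((t,v),z')$ is the probability distribution of $v'+g(t)-g(t')$. Therefore
$$\sum_{v\in\mathbb F_q}\big(w((t,v),z')-1/q\big)^2=\frac1q\sum_{a\ne0}\big|\phi\big(a(\Gamma(t)-\Gamma(t'))\big)\big|^2.$$

Any four distinct vectors $(1,t,t^2,t^3)$ are linearly independent. Hence $a(\Gamma(t)-\Gamma(t'))$, with $a\neq0$ and $t\neq t'$, determines $(a,t,t')$ up to the replacement $(a,t,t')\mapsto(-a,t',t)$. Summing over $t$ and $z'$ gives at most $(H/q)\cdot2q=2H$. $\square$

**Lemma 4.2.** *For each $g\in\mathcal D$, let $F_g:\mathbb F_q\to[-1,1]$ have sum zero. Let $\delta>0$ and let $H\ge1$ be an integer. At most $3q\delta^{-2}H^{-1/2}$ columns contain $H$ or more points $(t,v)$ with*
$$\mathbf E_gF_g(v-g(t))\ge\delta.$$

*Proof.* Suppose that there are $r\ge1$ such columns. Form $T$ by choosing exactly $H$ of these points in each of them, so that $\#T=rH$. Let $n_g(c)$ be the number of points of $T$ on the curve $g+c$. Then
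$$\delta\,\#T\le\mathbf E_g\sum_cF_g(c)\big(n_g(c)-\#T/q\big).$$
By the Cauchy–Schwarz inequality,
$$\delta^2(\#T)^2\le q\,\mathbf E_g\sum_c\big(n_g(c)-\#T/q\big)^2=q\sum_{z,z'\in T}\big(w(z,z')-1/q\big).$$

The pairs within a column contribute at most $\#T$ to the last sum. By Cauchy–Schwarz and Lemma 4.1, the other pairs contribute at most $\#T\sqrt{2H}$. Thus $rH\le q\delta^{-2}(1+\sqrt{2H})$, which gives the claim. $\square$

### 4.2. Containers for non-Poisson sets

Let $\mathcal L$ be a set of curves, let $R\ge1$, and let $\Pi\subseteq\mathbb F_q^2$. Write $\nu(b)$ for the number of points of $\Pi$ on $b$, and define the factorial moments
$$m_j(g)=\frac1q\sum_{\substack{c\in\mathbb F_q\\ g+c\in\mathcal L}}\big(\nu(g+c)\big)_j.$$

We say that $\Pi$ is *admissible* if every column, and every curve in $\mathcal L$, contains at most $R$ points of $\Pi$. We say that a direction $g$ is *$j$-defective* if
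$$\left|m_{j+1}(g)-\frac{\#\Pi}q\,m_j(g)\right|>\frac1R.$$
For a Poisson distribution the corresponding difference is zero.

The following result is our main tool.

**Proposition 4.3.** *Fix integers $j\ge0$ and $B\ge1$. Let $q$ be sufficiently large, and suppose that*
$$R\ge(\log q)^2\qquad\text{and}\qquad R^{(B+1)(j+3)}\le q^{1/5}.\tag{4.1}$$
*For every set of curves $\mathcal L$ there is a family $\mathfrak T$ of subsets of $\mathbb F_q^2$, with $\#\mathfrak T\le\exp(qR^{2-B})$, that has the following properties.*

1. *Each $T\in\mathfrak T$ has at most $qR^{6j+15}$ points.*
2. *If $\Pi$ is admissible and at least $q^2$ directions are $j$-defective, then $\#(\Pi\cap T)\ge qR^{-j-2}$ for some $T\in\mathfrak T$.*

*Proof.* Let $\Pi$ be as in (2). Note that $\#\Pi\le qR$. Let $\mathcal D$ be the set of $j$-defective directions, and let $\epsilon_g$ be the sign of $m_{j+1}(g)-(\#\Pi/q)m_j(g)$. We construct a set $T$ with the required size and intersection, and then count the sets that can arise.

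**Step 1: a function that is large at many points of $\Pi$.** For $z\in\mathbb F_q^2$, let $\nu_{g,z}$ be the number of points of $\Pi\setminus\{z\}$ on $b_{g,z}$. Put
$$V(z)=\mathbf E_g\,\epsilon_g\Big(\mathbf 1_{\mathcal L}(b_{g,z})\,(\nu_{g,z})_j-m_j(g)\Big).$$
Admissibility gives $|V|\le R^j$. Since $n(n-1)_j=(n)_{j+1}$, we have
$$\sum_{z\in\Pi}V(z)=q\,\mathbf E_g\left|m_{j+1}(g)-\frac{\#\Pi}q\,m_j(g)\right|>\frac qR.$$

Let $\tau=1/(2R^2)$ and $\Pi_1=\{z\in\Pi:V(z)\ge\tau\}$. The points of $\Pi\setminus\Pi_1$ contribute at most $q/(2R)$ to this sum. Hence
$$\#\Pi_1\ge\tfrac12\,qR^{-j-1}.\tag{4.2}$$

**Step 2: the function is rarely large elsewhere.** Let $W=\{z\notin\Pi:V(z)\ge\tau/3\}$. For $z=(t,v)\notin\Pi$ we have $V(z)=R^j\,\mathbf E_gF_g(v-g(t))$, where
$$F_g(c)=\epsilon_gR^{-j}\Big(\mathbf 1_{\mathcal L}(g+c)\big(\nu(g+c)\big)_j-m_j(g)\Big).$$
These functions satisfy the hypotheses of Lemma 4.2. We apply that lemma with $\delta=1/(6R^{j+2})$ and $H=\lceil R^{6j+14}\rceil$. It shows that at most $108qR^{-j-3}$ columns contain $H$ or more points of $W$.

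Next, let
$$\mathcal E=\Big\{z\in\mathbb F_q^2:\ \sideset{}{^*}\sum_{z'\in\Pi}\big(w(z,z')-1/q\big)^2>q^{-1/2}\Big\}.$$
By Lemma 4.1, $\#\mathcal E\le2Rq^{1/2}$. For $z\notin\mathcal E$ we have
$$\sum_{z'\in\Pi\setminus\{z\}}w(z,z')^2\le2q^{-1/2}+2\,\#\Pi/q^2\le4q^{-1/2}.\tag{4.3}$$

Call a column *exceptional* if it meets $\mathcal E$ or contains at least $H$ points of $W$. The number of points of $\Pi$ in exceptional columns is at most
$$108qR^{-j-2}+2R^2q^{1/2}.\tag{4.4}$$

**Step 3: approximation from a small sample.** Put $s=R^{-B}$ and $r=\lceil q^{1/2}\rceil$. Form $\Pi'\subseteq\Pi$ by keeping each point independently with probability $s$. Independently of this, choose independent uniform elements $g_1,\ldots,g_r$ of $\mathcal D$.

Let $\nu'_{g,z}$ be the number of points of $\Pi'\setminus\{z\}$ on $b_{g,z}$, and define
$$\psi_g(z)=\epsilon_g\Big(\mathbf 1_{\mathcal L}(b_{g,z})\,s^{-j}(\nu'_{g,z})_j-m_j(g)\Big),$$
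$$V'(z)=\mathbf E_g\psi_g(z),\qquad \widehat V(z)=\frac1r\sum_{l=1}^r\psi_{g_l}(z).$$
With $G=R^{(B+1)j}$, both terms inside the bracket defining $\psi_g$ lie in $[0,G]$.

The expectation of $s^{-j}(\nu'_{g,z})_j$ is $(\nu_{g,z})_j$, so the expectation of $V'(z)$ is $V(z)$. Including or excluding a point $z'\ne z$ changes $V'(z)$ by at most $Gw(z,z')$, and the point $z$ itself has no effect. By (4.3) and Lemma 3.2, for $z\notin\mathcal E$,
$$\mathbf P\big(|V'(z)-V(z)|\ge\tau/6\big)\le2\exp\left(-\frac{\tau^2q^{1/2}}{72G^2}\right).$$
Conditionally on $\Pi'$, Lemma 3.2 gives the same bound for $\mathbf P(|\widehat V(z)-V'(z)|\ge\tau/6)$.

By (4.1), $\tau/G\ge q^{-1/5}/2$. Both probabilities are therefore at most $2\exp(-q^{1/10}/288)$, and we may sum them over all $z\notin\mathcal E$. Also, Markov's inequality gives $\#\Pi'\le2qR^{1-B}$ with probability at least $1/2$. We can thus fix a sample for which
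$$\#\Pi'\le2qR^{1-B}\qquad\text{and}\qquad|\widehat V(z)-V(z)|<\tau/3\quad\text{for all }z\notin\mathcal E.$$

**Step 4: the container.** Let $\widehat W=\{z:\widehat V(z)\ge2\tau/3\}$. Let $T$ be the part of $\widehat W$ lying in columns that contain at most $2H$ points of $\widehat W$. Then $\#T\le2Hq\le qR^{6j+15}$.

Within a column that is not exceptional, we have
$$\Pi_1\subseteq\widehat W\subseteq\Pi\cup W.$$
Such a column contains at most $R+H\le2H$ points of $\widehat W$, so all its points of $\Pi_1$ belong to $T$. From (4.1), (4.2) and (4.4), for large $q$,
$$\#(\Pi\cap T)\ge\tfrac12qR^{-j-1}-108qR^{-j-2}-2R^2q^{1/2}\ge qR^{-j-2}.$$

Given $\mathcal L$, the function $\widehat V$, and hence $T$, is determined by $\Pi'$ and the $r$ triples $(g_l,\epsilon_{g_l},qm_j(g_l))$. The last entry is an integer in $[0,q^2]$, so there are at most $q^6$ choices for each triple. By (4.1), the logarithm of the number of possible sets $T$ is
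$$O\big((qR^{1-B}+q^{1/2})\log q\big),$$
which is at most $qR^{2-B}$ for large $q$. We take $\mathfrak T$ to be the family of all sets $T$ obtained in this way. $\square$

## 5. Proofs of the main results

### 5.1. Proof of Theorem 2.3

**Parameters.** Put $\mu=\lambda(U)$ and $\varpi=e^{-\mu}\mu^i/i!$. We may assume $\mu>0$. Fix an integer $J>i$ with
$$\frac{2\mu^J}{i!\,(J-i)!}<\frac\eta8.\tag{5.1}$$
Let $B=5+\lceil(7J+12)/\kappa\rceil$, and fix $\gamma>0$ such that
$$(B+1)(J+3)\gamma\le1/5\qquad\text{and}\qquad B\gamma\le\vartheta.$$
Put $R=L^\gamma$, and take $q$ and $\mathcal A$ from Lemma 3.3. Then $LR\le q\le2LR$, and (4.1) holds for all $j<J$.

We call an event *negligible* if its probability is $O(L^{-1}R^{-1/2})$. This is the same as $O(R^{1/2}/q)$.

**The configuration in $\mathbb F_q^2$.** Choose $\mathbf x\in\mathsf T_d$, $u\in\mathsf T$ and $h\in\{1,\ldots,N\}$ uniformly and independently, and put $f=f_{\mathbf x}+u$. Since $d\ge3$, the values of $f$ modulo one at any four distinct integers are independent and uniform. Indeed, by the Vandermonde determinant, every non-trivial character of these four values depends non-trivially on $(u,x_1,x_2,x_3)$.

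Define
$$\mathcal B=\{n\in\mathbb Z\cap(-N,N):\ f(n)\in M^{-1}U+q^{-1}\mathbb Z\},\qquad\mathcal C=\mathcal B\cap(\mathcal A-h).$$
The diameter of $M^{-1}U$ is less than $1/q$. So for $n\in\mathcal B$ there is a unique $v(n)\in\mathbb F_q$ with
$$f(n)+v(n)/q\in M^{-1}U+\mathbb Z.$$
We call $z(n)=(n\bmod q,\,v(n))$ the *cell* of $n$. For given $n$ and $v$, the event that $n\in\mathcal B$ and $v(n)=v$ has probability $\mu/M$. For a curve $b$ and $|n|<N$,
$$f(n)+b(n)/q\in M^{-1}U+\mathbb Z\iff n\in\mathcal B\ \text{ and }\ z(n)\in b.\tag{5.2}$$

Call $n\in\mathcal B$ *isolated* if no other element of $\mathcal B$ has the same cell. We now define two objects.

- $\mathcal L$ is the set of curves $b$ such that $z(n)\in b$ for at most $R^{1/2}N/M$ elements $n\in\mathcal B$.
- $\Pi$ is the set of cells of those isolated $n\in\mathcal C$ whose residue class modulo $q$ contains at most $R$ elements of $\mathcal C$.

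It is essential that $\mathcal B$, the cells and $\mathcal L$ do not depend on $h$.

**Step 1: the sizes of these sets.** We claim that, outside a negligible event,
$$\#\mathcal B\le3\mu qN/M,\qquad\#\mathcal C=(\mu+o(1))q,\qquad\#\mathcal C-\#\Pi=o(q).\tag{5.3}$$

In this step we fix $h$. Each of $\#\mathcal B$ and $\#\mathcal C$ is a sum of pairwise independent indicators, so its variance is at most its mean. The first mean is at most $2\mu qN/M$, and the second is $(\mu+o(1))q$. Chebyshev's inequality gives the first two claims, where for $\#\mathcal C$ we use the deviation $qR^{-1/4}$.

Let $Y_1$ count the pairs $(n,n')\in\mathcal C\times\mathcal B$ with $n\ne n'$ and $z(n)=z(n')$. Let $Y_2$ count the pairs $(n,n')\in\mathcal C^2$ with $n\ne n'$ and $n\equiv n'\bmod q$. Then
$$\#\mathcal C-\#\Pi\le Y_1+Y_2/(R-1).$$
Using Lemma 3.3 and $N/M\le L^{1+o(1)}$, we find
$$\mathbf EY_1\le M\cdot\frac{2N}q\cdot q\Big(\frac\mu M\Big)^2\le qR^{-1+o(1)},\qquad \mathbf EY_2\le M\cdot\frac{2M}q\Big(\frac{\mu q}M\Big)^2\ll q.$$

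Disjoint pairs give independent indicators. The variances are therefore bounded by the contributions of pairs that share at least one integer:
$$\operatorname{Var}Y_1\ll\mathbf EY_1+M\Big(\frac Nq\Big)^2\frac q{M^3}\ll q,\qquad\operatorname{Var}Y_2\ll\mathbf EY_2+M\Big(\frac Mq\Big)^2\Big(\frac qM\Big)^3\ll q.$$
Thus $Y_1\le qR^{-1/4}$ and $Y_2\le qR^{1/2}$ outside a negligible event. This proves (5.3).

**Step 2: admissibility.** By construction, $\Pi$ has at most $R$ points in each column. Now fix $f$, so that only $h$ is random. For $b\in\mathcal L$, apply Lemma 3.4 with
$$\mathcal T=\{n\in\mathcal B:z(n)\in b\},\qquad\sigma=1-\gamma/10,\qquad m=R.$$
Here $k=\lfloor R^{1/10}\rfloor$, and
$$\#\mathcal T\le R^{1/2}L^{\kappa\vartheta+o(1)},\qquad\kappa\min\{\sigma,\vartheta\}\ge\kappa\vartheta-\gamma/10.$$
Hence the probability that $b$ contains more than $R$ points of $\Pi$ is at most $(R^{-2/5+o(1)})^k\le e^{-k}$. Summing over at most $q^4$ curves, we see that $\Pi$ is admissible outside a negligible event.

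**Step 3: there are few defective directions.** Keep $f$ fixed, and let $0\le j<J$. Proposition 4.3 provides a family $\mathfrak T$ that does not depend on $h$. For $T\in\mathfrak T$, let $\mathcal T$ be the set of isolated $n\in\mathcal B$ with $z(n)\in T$. Then
$$\#\mathcal T\le\#T\le qR^{6j+15},\qquad\#(\Pi\cap T)\le\#(\mathcal T\cap(\mathcal A-h)).$$

Apply Lemma 3.4 with $\sigma=(B-5)\gamma<\vartheta$ and $m=qR^{-j-2}$. Now $k=\lfloor LR^{5-B}\rfloor$, and $m\ge2k$. By the choice of $B$,
$$\mathbf P\big(\#(\Pi\cap T)\ge qR^{-j-2}\big)\le\Big(R^{7j+17-\kappa(B-5)+o(1)}\Big)^k\le e^{-k}.$$
On the other hand,
$$\#\mathfrak T\le\exp(2LR^{3-B})\le e^{k/2}.$$
We sum over $T\in\mathfrak T$ and use Step 2. Outside a negligible event, fewer than $q^2$ of the $q^3$ directions are $j$-defective.

**Step 4: the zero direction.** Let $g$ be a direction, with its coefficients represented by integers. The map $f\mapsto f+g/q$ preserves the distribution of $f$. It leaves $\mathcal B$ and $\mathcal C$ unchanged, and replaces $v(n)$ by $v(n)-g(n)$. It therefore moves $\Pi$ and $\mathcal L$ by the same shear, and takes the direction $g$ to the direction $0$.

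Consequently all directions have the same probability of being $j$-defective. By Step 3, this probability is at most $1/q+O(L^{-1}R^{-1/2})$. So, outside a negligible event, (5.3) holds and the direction $0$ is not $j$-defective for any $j<J$.

On this event, at most $3\mu qR^{-1/2}$ constant curves lie outside $\mathcal L$. Hence $m_0(0)=1+o(1)$, and by induction
$$m_j(0)=\mu^j+o(1),\qquad0\le j\le J.$$

For integers $n\ge0$, the Bonferroni inequalities give
$$\left|\mathbf 1_{n=i}-\sum_{r=0}^{J-i-1}\frac{(-1)^r(n)_{i+r}}{i!\,r!}\right|\le\frac{(n)_J}{i!\,(J-i)!}.$$
We average this with $n=\nu(c)$ over the constant curves $c\in\mathcal L$, and compare with the Taylor expansion of $e^{-\mu}$. By (5.1),
$$\left|\frac1q\#\{c\in\mathbb F_q:\ c\in\mathcal L,\ \nu(c)=i\}-\varpi\right|\le\frac\eta8+o(1).$$

By (5.2) and (5.3), for all but $o(q)$ values of $c$ we have $c\in\mathcal L$ and
$$\nu(c)=\#\{n\in\mathcal A:\ f(n-h)+c/q\in M^{-1}U+\mathbb Z\}.$$
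For a polynomial $f$, let $\Phi(f)$ be the proportion of $c\in\mathbb F_q$ for which exactly $i$ elements $n\in\mathcal A$ satisfy $f(n)+c/q\in M^{-1}U+\mathbb Z$. We have shown that $|\Phi(f(X-h))-\varpi|\le\eta/4$ outside a negligible event.

For each $h$, the substitution $X\mapsto X-h$ acts on $(u,\mathbf x)$ by a unipotent integer matrix followed by a translation. So $f(X-h)$ has the same distribution as $f$, and
$$\mathbf P\big(|\Phi(f_{\mathbf x}+u)-\varpi|>\eta/4\big)\ll L^{-1-\gamma/2}.\tag{5.4}$$

**Step 5: conclusion.** The elements of $\mathcal S_N\setminus\mathcal A$ affect the count only for a set of $u$ of measure $o(1)$. Thus, uniformly in $\mathbf x$,
$$\int_{\mathsf T}\Phi(f_{\mathbf x}+u)\,du=E_N(\mathbf x;U,i)+o(1).$$
Suppose that $|E_N(\mathbf x;U,i)-\varpi|>\eta$ and $N$ is large. Since $|\Phi-\varpi|\le1$, we then have $|\Phi(f_{\mathbf x}+u)-\varpi|>\eta/4$ on a set of $u$ of measure at least $\eta/4$. Fubini's theorem and (5.4) now give Theorem 2.3 with $c=\gamma/2$. $\square$

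### 5.2. Proofs of Theorem 2.2 and Corollary 2.4

Fix $U$, $i$ and $0<\varepsilon<1$. Let $N_r$ be the $M_r$-th element of $\mathcal S$, where $M_r=\lceil(1+\varepsilon)^r\rceil$. Then $\log N_r\gg r$. By Theorem 2.3 and the Borel–Cantelli lemma, for almost all $\mathbf x$ the required limit holds along $N_r$.

Let $N_r\le N\le N_{r+1}$ with $r$ large, so that $M_r\le M\le(1+2\varepsilon)M_r$. The counts defining $E_N$ and $E_{N_r}$ differ on a set of $u$ of measure at most
$$(M-M_r)\frac{\lambda(U)}M+M_r\,\lambda\big(M^{-1}U\,\triangle\,M_r^{-1}U\big)=O_U(\varepsilon).$$
Letting $\varepsilon\to0$ through a countable set gives the limit along all $N$, for almost all $\mathbf x$.

We apply this to all $i$ and all $U$ with rational endpoints. The remaining sets $U$ are covered by the inequality
$$|E_N(\mathbf x;U,i)-E_N(\mathbf x;U',i)|\le\lambda(U\triangle U').$$
This proves Theorem 2.2.

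For Corollary 2.4, observe that for $0<s<M$,
$$E_N(\mathbf x;[0,s],0)=\frac1M\sum_{r=1}^M\max\{M\delta_r-s,0\}.$$
These convex functions of $s$ converge to the differentiable function $e^{-s}$. Hence their right derivatives, which equal $-M^{-1}\#\{r:M\delta_r>s\}$, converge to $-e^{-s}$. $\square$

### 5.3. Proof of Proposition 2.5

By Khintchine's theorem, almost every $x$ has infinitely many approximations
$$|x-a/m|\le\frac1{m^2\log m\,\log\log m}.$$
Fix an integer $K\geq 1$, and let $N$ be the $Km$-th prime. Then $M=Km$ and $N\sim Km\log m$. The points $xp$, $p\le N$, lie in $m$ arcs of length $o(1/m)$. Therefore
$$1-E_N(x;[0,1],0)\le m\big(1/M+o(1/m)\big)=1/K+o(1).$$
Since $K$ is arbitrary, the result follows. $\square$

## 6. Further comments

**Remark 6.1.** The condition $d\ge3$ gives both the four-wise independence in Section 5 and the linear independence in Lemma 4.1. The latter allows us to work with a proportion $1/q$ of all directions. For $q=(\log N)^{1+\gamma}$, this proportion is just small enough for the Borel–Cantelli lemma. We expect Theorem 2.2 to hold for $d=2$ as well, but we have not proved it.

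**Remark 6.2.** The sieve hypothesis is used, through Lemma 3.4, to show that the configuration $\Pi$ is unpredictable. This source of randomness disappears for $\mathcal S=\mathbb N$, because a translate of an interval is again an interval. Proposition 4.3 still applies in that case, but one needs a different reason why $\Pi$ rarely has many points in a container. For monomials, the invariance under $X\mapsto X-h$ is lost as well.
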